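\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[The weak Cayley conjecture and bounds for $h^*$-polynomials]{The weak Cayley conjecture and nearly optimal upper bounds for $h^*$-polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
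We show that a lattice polytope whose $h^*$-polynomial has degree $d\geq1$ and leading coefficient $k$ has normalized volume at most $(8d)^{16d}\,k\,(s_d-1)^2$, where $s_d$ is the doubly exponential Sylvester sequence. The simplices of Zaks, Perles, and Wills show that this is optimal up to the first factor.

The proof uses a new Cayley decomposition theorem. A lattice polytope of degree $d$ and dimension greater than $2d$ is a nontrivial Cayley sum, which is the weak form of a conjecture of Dickenstein and Nill. The summands can be taken in dimension at most $4d-2$, and at most $2d$ for spanning polytopes. The constants $2$ and $4$ are best possible. An appendix gives consequences for adjoint bundles and dual defects of toric varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^n$ be a lattice polytope of dimension $n$. Its $h^*$-polynomial is defined by
\[
\sum_{m\geq0}|mP\cap\Z^n|\,t^m=\frac{h^*_0+h^*_1t+\cdots+h^*_dt^d}{(1-t)^{n+1}},\qquad h^*_d\neq0,
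\]
and $d$ is the degree of $P$. The coefficients are nonnegative integers that add up to the normalized volume $\Vol(P)=n!\vol(P)$. The first dilate of $P$ with an interior lattice point is $(n+1-d)P$, and it has exactly $h^*_d$ of them. We refer to \cite{BR} for these facts.

Haase, Nill, and Payne \cite{HNP} proved a conjecture of Batyrev by bounding $\Vol(P)$ in terms of $d$ and $k=h^*_d$ alone. Their bound has the form $k^N\cdot2^{2^{O(N)}}$, with $N=(d^2+19d-4)/2$. Better bounds are known in degree two \cite{Treutlein} and for certain trinomials \cite{Tsuchiya}, but we know of no improvement in general. The largest known examples come from the Sylvester sequence $2,3,7,43,\ldots$, defined by $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$. The simplex
\[
\conv\big(0,\ s_1e_1,\ \ldots,\ s_{d-1}e_{d-1},\ (k+1)(s_d-1)e_d\big)
\]
of Zaks, Perles, and Wills \cite{ZPW} has degree $d$, leading coefficient $k$, and normalized volume $(k+1)(s_d-1)^2$. We show that no polytope, of any dimension, does much better.

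\begin{theorem}\label{main}
If $P$ is a lattice polytope of degree $d\geq1$ with $h^*_d=k$, then
\[
\Vol(P)\ \leq\ (8d)^{16d}\cdot k\cdot(s_d-1)^2.
\]
\end{theorem}

\noindent Since $\log s_d$ has order $2^d$, the largest possible volume is $k\cdot s_d^{\,2+o(1)}$ as $d\to\infty$, uniformly in $k$. This appears to be new even for $d=n$, which is Hensley's problem of bounding the volume of a polytope with $k\geq1$ interior lattice points \cite{Hensley}. Averkov, Kr\"umpelmann, and Nill solved that problem for simplices, up to a factor linear in $n$ \cite{AKN20}. For arbitrary polytopes, the bounds on $\log(\Vol(P)/k)$ in \cite{LZ,Pikhurko,AKN15,AKN20} have order at least $n2^n$. We do not obtain the exact maximum. For $d=n\geq3$ it is conjectured to be $(k+1)(s_d-1)^2$, and this was recently proved for $n=3$ \cite{LTTZ}.

As in \cite{HNP}, the dependence on the dimension is removed by a Cayley decomposition. The Cayley sum $P_0*\cdots*P_l$ of lattice polytopes in $\R^q$ is the convex hull of the polytopes $P_j\times e_j$ in $\R^q\times\R^{l+1}$. A Cayley decomposition of $P$ is a unimodular equivalence with such a sum, where $n=q+l$. It is nontrivial if $l\geq1$, so $P$ has a nontrivial decomposition exactly when it has lattice width one.

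It is shown in \cite{HNP} that there is always a decomposition with $q\leq(d^2+19d-4)/2$. Dickenstein and Nill conjectured that there is one with $q\leq2d$, and proved this for smooth polytopes \cite{DN}. It also holds for Gorenstein polytopes \cite{HNP}. Higashitani found counterexamples among simplices \cite{Higashitani}, leaving open the weak form of the conjecture, that $n>2d$ forces a nontrivial decomposition. Linear bounds are known for simplices \cite{Nill}, under stronger hypotheses coming from adjunction theory \cite{DHNP,GH}, and for a combinatorial analogue of the problem \cite{NP}. We call $P$ spanning if its lattice points affinely generate $\Z^n$.

\begin{theorem}\label{Cayley}
Let $P$ be a lattice polytope of dimension $n$ and degree $d\geq1$.
\begin{enumerate}
\item If $n>2d$, then $P$ has a nontrivial Cayley decomposition.
\item $P$ is a Cayley sum of lattice polytopes in $\R^q$ with $q\leq4d-2$.
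\item If $P$ is spanning, then one can take $q\leq2d$.
\end{enumerate}
\end{theorem}

\noindent Parts (1) and (3) are sharp for every $d$, because the second dilate of a unimodular $2d$-simplex is spanning, has degree $d$, and has width two. Part (2) is asymptotically sharp, and we can determine the second order term up to a logarithmic factor. Let $q(d)$ be the least integer such that every lattice polytope of degree at most $d$ has a Cayley decomposition with $q\leq q(d)$.

\begin{theorem}\label{sharp}
There are positive constants $C_1$ and $C_2$ such that, for all large $d$,
\[
4d-C_1\,d^{2/3}(\log d)^{1/3}\ \leq\ q(d)\ \leq\ 4d-C_2\,d^{2/3}.
\]
\end{theorem}

\noindent In particular, the conjecture of Dickenstein and Nill cannot be repaired by any linear bound with slope less than $4$.

\smallskip

We prove Theorem~\ref{Cayley} in Section~\ref{existence}, using the vanishing cycles of a singular Laurent polynomial supported on $P$. Theorem~\ref{sharp} is proved in Section~\ref{codes}. Section~\ref{bounds} deduces Theorem~\ref{main} from Theorem~\ref{Cayley}(2) by the geometry of numbers, and for $d=n$ it is independent of the earlier sections. The appendix translates the results to toric varieties.

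\section{Cayley decompositions from vanishing cycles}\label{existence}

Let $M=\Z^{n+1}$, let the height $h$ be the last coordinate, and place $P$ in the hyperplane $h=1$. Put $A=P\cap M$, and let $M'\subset M$ be the subgroup of finite index generated by $A$. A Cayley decomposition of $P$ with $l+1$ summands amounts to an expression of $h$ as a sum of $l+1$ nonzero linear functionals that take values in $\{0,1\}$ on $A$ and are integral on $M$. We will first find functionals that are integral only on $M'$, but whose fractional parts are controlled by the degree. Theorem~\ref{Cayley} then follows by adding them up in groups.

\begin{proposition}\label{key}
There are nonzero linear functionals $u_0,\ldots,u_r\colon M\to\Q$, with sum $h$ and with values in $\{0,1\}$ on $A$, and numbers $\epsilon_0,\ldots,\epsilon_r\in\{0,\frac12\}$, such that for every $y\in M$ the set $I(y)=\{i: u_i(y)+\epsilon_i\notin\Z\}$ satisfies
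\[
n-r+|I(y)|\ \leq\ 2d.
\]
If $r=n$, then every $\epsilon_i$ is zero.
\end{proposition}

\noindent The proof needs three lemmas. We write $T=\Hom(M,\C^*)$, and let $\pi\colon T\to(\C^*)^A$ be given by the monomials $t^a$, for $a\in A$. It is a finite covering of the closed subtorus $T'=\Hom(M',\C^*)$. The height defines a subgroup $\C^*\subset T$ that acts on $\C^A$ by scaling. Linear forms on $\C^A$ are regarded as functions on $T$ and $T'$. Cohomology has complex coefficients.

The first lemma is a case of projective biduality \cite[Chapter~1]{GKZ}.

\begin{lemma}\label{contact}
There are a linear form $F$ on $\C^A$ and a linear subspace $V\subset\ker F$ such that the critical scheme of $F|_{T'}$ is nonempty, reduced, and equal to $W=V\cap(\C^*)^A$.
\end{lemma}

\begin{proof}
Let $\cN$ be the set of pairs $(t,F)$, where $t\in T'$ and $F$ is a linear form that vanishes on the tangent space of $T'$ at $t$. It is smooth and irreducible of dimension $|A|$. Let $\Delta$ be the closure of its image under the second projection, and choose a general $F\in\Delta$. The fiber $W$ over $F$ is the critical scheme of $F|_{T'}$. By generic smoothness, $\cN\to\Delta$ is a submersion along $W$, so $W$ is smooth and nonempty of dimension $|A|-\dim\Delta$.

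Since $T'$ is stable under scaling, $F(t)=0$ on $\cN$. Differentiating gives $\dot F(t)=0$ for every tangent vector $(\dot t,\dot F)$ of $\cN$. Hence $W$ lies in the annihilator $V$ of the tangent space of $\Delta$ at $F$. Now $W$ is closed in the irreducible variety $V\cap(\C^*)^A$ and has the same dimension, so they are equal.
\end{proof}

The degree enters through the next lemma, which is in the spirit of the computations of Danilov and Khovanski\u{\i} \cite{DK}.

\begin{lemma}\label{Hodge}
Suppose $d\geq1$, and let $Z\subset T/\C^*$ be cut out by $e$ general linear forms on $\C^A$. If $m=n-e$ is at least $2d-1$, then the natural map $H^m_c(Z)\to H^m(Z)$ is zero.
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $P$. Let $D$ be its boundary, and let $L$ be the line bundle given by $P$, which is generated by the monomials in $A$. By Bertini's theorem, our $e$ sections of $L$ cut out a smooth compactification $\overline Z$ of $Z$ that is transverse to the strata of $D$.

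We claim that
\begin{equation}\label{vanishing}
H^{p+i}(X,L^{-i})=0\qquad\text{for }p\geq d\text{ and }i\geq0.
\end{equation}
For $i=0$ this holds because $\cO_X$ has no higher cohomology. For $i>0$, the cohomology of $L^{-i}$ is concentrated in degree $n$, and its dimension is the number of interior lattice points of $iP$ \cite[Theorem~9.2.7]{CLS}. If $p+i=n$, then $i\leq n-d$, and there are no such points.

By the Koszul resolution, \eqref{vanishing} also holds with $\overline Z$ in place of $X$. Since $\Omega^1_X(\log D)$ is trivial, there is an exact sequence of vector bundles on $\overline Z$,
\[
0\to(L^{-1})^{\oplus e}\to\cO^{\oplus n}\to\Omega^1_{\overline Z}(\log D)\to0.
\]
Each exterior power of the last bundle therefore has a left resolution whose $i$-th term is a sum of copies of $L^{-i}$. By \cite{Deligne}, it follows that
\[
\mathrm{Gr}_F^{m-p}H^m(Z)=H^p\big(\overline Z,\Omega^{m-p}_{\overline Z}(\log D)\big)=0\qquad\text{for }p\geq d.
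\]
The image of $H^m(\overline Z)$ in $H^m(Z)$ is thus a pure Hodge structure of weight $m$ whose types $(p',p)$ satisfy $p\leq d-1$. By Hodge symmetry, they also satisfy $p'\leq d-1$. Since $m>2d-2$, the image is zero, and the map in the lemma factors through it.
\end{proof}

The third lemma will produce classes on which this map does not vanish. The total monodromy of a rank one local system on a cone means its monodromy along the loops $\theta\mapsto e^{2\pi\sqrt{-1}\theta}v$.

\begin{lemma}\label{arrangement}
Let $W$ be the complement of finitely many linear hyperplanes in $V=\C^\kappa$, and let $\cL$ be a rank one local system on $W$ with total monodromy $-1$. Suppose that the hyperplanes around which $\cL$ has nontrivial monodromy intersect only in the origin. Let $g$ be a general linear form, and put $U=W\cap\{g=1\}$. Then
\[
H^{\kappa-1}_c(U,\cL)\to H^{\kappa-1}(U,\cL)
\]
is not zero.
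\end{lemma}

\begin{proof}
We use the following properties of the Fourier--Sato transform; see \cite{Brylinski} and \cite[\S\S3.7, 5.5, 10.3]{KS}. Up to a shift, it is an exact equivalence $\cK\mapsto\widehat\cK$ between monodromic perverse sheaves on $V$ and on $V^*$, and the stalk of $\widehat\cK$ at $g$ is $R\Gamma_c(\{\mathrm{Re}\,g\leq0\},\cK)$. It preserves characteristic varieties, viewed in $V\times V^*$. For a subspace $B\subset V$, it matches pullbacks from $V/B$ with sheaves supported on $B^\perp$.

The inclusion $j\colon W\to V$ is affine, so $\cK_!=j_!\cL[\kappa]$ and $\cK_*=Rj_*\cL[\kappa]$ are perverse. The image $\cK$ of $\cK_!\to\cK_*$ is simple. Its characteristic variety is a union of spaces $B\times B^\perp$, where $B$ runs over some flats of the arrangement. The support of $\widehat\cK$ is the union of the corresponding $B^\perp$. This support is irreducible, since $\widehat\cK$ is simple, so it is a single $B^\perp$, and $\cK$ is pulled back from $V/B$. The stalks of $\cK$ are nonzero on $W$, and they vanish at a general point of each hyperplane with nontrivial monodromy. Each such hyperplane must therefore contain $B$, and $B=0$. Hence $\widehat\cK$ has full support. Near a general $g$ all three transforms are shifted local systems, so $\widehat\cK_!\to\widehat\cK_*$ is nonzero on the stalk at $g$.

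It remains to identify this map. The stalks of $\cK_!$ and $\cK_*$ at the origin vanish, and their cohomology sheaves have monodromy $-1$ on every punctured line through the origin. So they have no compactly supported cohomology on $\{g=0\}$. The rest of $\{\mathrm{Re}\,g\leq0\}$ is, by scaling, the product of $\{g=1\}$ with a closed half plane minus a boundary point. Up to a shift, the map of stalks is therefore
\[
R\Gamma_c(U,\cL)[\kappa]=R\Gamma_c(\{g=1\},\cK_!)\to R\Gamma_c(\{g=1\},\cK_*).
\]
View $\{g=1\}$ as an affine chart of $\PP(V)$. The hyperplane at infinity is transverse to all flats, so near each of its points $\cK_*|_{\{g=1\}}$ is an exterior product in which one factor is a local system with monodromy $-1$ on a punctured disc. Its extension by zero to $\PP(V)$ thus agrees with its derived direct image. Hence the target above is $R\Gamma(\{g=1\},\cK_*)=R\Gamma(U,\cL)[\kappa]$. We conclude that $H^i_c(U,\cL)\to H^i(U,\cL)$ is nonzero for some $i$, and $i=\kappa-1$ because $U$ is smooth and affine.
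\end{proof}

The passage from a linear space in a toric variety to a Cayley structure, with which the next proof begins, is well known \cite{Ito,FI}. The use of quadratic singularities in an odd number of variables comes from the theory of Lefschetz pencils \cite{SGA7}.

\begin{proof}[Proof of Proposition~\ref{key}]
Take $F$, $V$, and $W$ as in Lemma~\ref{contact}. Let $H_0,\ldots,H_r$ be the distinct hyperplanes of $V$ cut out by the coordinates of $\C^A$. For $y\in M'$, the monomial $t^y$ restricts to a unit on $W$, and we let $u_i(y)$ be its order of vanishing along $H_i$. Each $a\in A$ has $u_i(a)=1$ for exactly one $i$, and $u_i(a)=0$ for the others. So the $u_i$ extend to nonzero functionals $M\to\Q$ with sum $h$.

Put $\rho=n+1-\dim V$. Since the critical scheme $W$ is smooth, the Hessian of $F$ is a nondegenerate quadratic form on the normal bundle of $W$ in $T'$, which has rank $\rho$. The character $\det\colon O(\rho,\C)\to\{\pm1\}$ then defines a rank one local system $\cE$ on $W$. Let $\epsilon_i$ be $0$ or $\frac12$ according as its monodromy around $H_i$ is $1$ or $-1$. If $r=n$, then the $u_i$ form a basis of the dual of $M\otimes\Q$. In that case $|A|=n+1$, so $F=0$ and $\cE$ is trivial.

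Scaling by $\zeta\in\C^*$ multiplies the Hessian by $\zeta$, so an orthonormal frame is continued along an orbit by the factor $\zeta^{-1/2}$. Hence $\cE$ has total monodromy $(-1)^\rho$. On $T'$, the sheaf $\pi_*\C$ is the direct sum, over $y\in M/M'$, of the rank one local systems $\cM_y$ spanned by the branches of $t^y$. Fix $y\in M$ and put $\cL=\cE\otimes\cM_y|_W$. Its total monodromy is again $(-1)^\rho$, because $h(y)$ is an integer. Its monodromy around $H_i$ is nontrivial exactly when $i\in I(y)$.

Let $\kappa$ be the codimension of $\bigcap_{i\in I(y)}H_i$ in $V$. Since all the $H_i$ together intersect in the origin, $\dim V\leq\kappa+r+1-|I(y)|$, that is, $n-r+|I(y)|\leq\rho+\kappa$. It is therefore enough to prove
\begin{equation}\label{rank}
\rho+\kappa\ \leq\ 2d.
\end{equation}
We do this for every pair $(F,V)$ with the properties stated in Lemma~\ref{contact}.

We may assume that $\rho$ is odd. Otherwise, replace $M$ by $M\oplus\Z^2$, add the last coordinate to the height, and replace $P$ by its convex hull with the points $(0,1)$, $(1,1)$, $(2,1)$ of $\Z^2$. This raises the dimension by two, and it raises the least height of an interior lattice point of the cone over $P$ by one. So it raises $d$ by one. Replace $F$ by $F+\xi_2(1-\xi_1)^2$, where $\xi_1,\xi_2$ are the new torus coordinates, and $V$ by $V\oplus\C(1,1,1)$. There is one new hyperplane, around which $\cE$ has monodromy $-1$ and $\cM_{(y,0)}$ is trivial, and the other monodromies are unchanged. Thus $\rho$ and $\kappa$ each increase by one, and \eqref{rank} is replaced by an equivalent inequality.

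Now $\rho$ is odd, so $F$ is a nonzero form that vanishes on a tangent space of $T'$. Hence $h^*_1=|A|-n-1>0$ and $d\geq1$. The total monodromy of $\cL$ is the product of its monodromies around the $H_i$, so $\kappa\geq1$. Put $e=\dim V-\kappa+1$, choose general linear forms $G_1,\ldots,G_e$ on $\C^A$, and define
\[
U=W\cap\{G_1=1,\ G_2=\cdots=G_e=0\}.
\]
Lemma~\ref{arrangement} applies to the restriction of $\cL$ to the general $\kappa$-dimensional subspace $V\cap\{G_2=\cdots=G_e=0\}$. Let $\Sigma=\pi^{-1}(U)$. Since $\cL$ is a direct summand of $\pi_*\pi^*\cE$, the map
\begin{equation}\label{onSigma}
H^{\kappa-1}_c(\Sigma,\pi^*\cE)\to H^{\kappa-1}(\Sigma,\pi^*\cE)
\end{equation}
is not zero.

Let $Y\subset T$ be the smooth variety defined by $G_1=1$ and $G_2=\cdots=G_e=0$. The general fiber $Y_\zeta$ of $F\colon Y\to\C$ has dimension
\[
m=n-e=\rho+\kappa-2.
\]
The $G_i$ are independent on $V$, so $Y$ meets $\pi^{-1}(W)$ transversally in $\Sigma$. By the Morse--Bott lemma, $F|_Y$ is locally $z_1^2+\cdots+z_\rho^2$ along $\Sigma=\{z_1=\cdots=z_\rho=0\}$. The reduced cohomology of the Milnor fiber has rank one and lies in degree $\rho-1$. The group $O(\rho,\C)$ acts on it by the determinant, and the Milnor monodromy acts by $(-1)^\rho=-1$. Let $\Psi$ be the complex of nearby cycles of $\C_Y$ on $Y_0$. Near the closed subset $\Sigma$, the generalized eigenspace of $\Psi$ for the eigenvalue $-1$ is therefore $\pi^*\cE[1-\rho]$, supported on $\Sigma$. So this is a direct summand of $\Psi$, and by \eqref{onSigma} the map $H^m_c(Y_0,\Psi)\to H^m(Y_0,\Psi)$ is not zero.

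For small $\zeta\neq0$, this map factors as
\[
H^m_c(Y_0,\Psi)\to H^m_c(Y_\zeta)\to H^m(Y_\zeta)\to H^m(Y_0,\Psi).
\]
To see this, choose an open embedding $\iota\colon Y\to\overline Y$ such that $F$ extends to a proper map $\overline Y\to\C$. The nearby cycles of $\iota_!\C$ and of $R\iota_*\C$ are complexes on $\overline Y_0$ that compute $H^*_c(Y_\zeta)$ and $H^*(Y_\zeta)$. Both restrict to $\Psi$ on the open subset $Y_0$, and the outer arrows are the adjunction maps.

Hence the middle arrow is not zero. The quotient map $T\to T/\C^*$ identifies $Y_\zeta$ with an open subset of
\[
Z=\{G_1-F/\zeta=G_2=\cdots=G_e=0\},
\]
so the middle arrow factors in turn through $H^m_c(Z)\to H^m(Z)$. Since $G_1,\ldots,G_e$ are general, the equations of $Z$ are general for all but finitely many $\zeta$. Lemma~\ref{Hodge} now gives $m\leq2d-2$, which is \eqref{rank}.
\end{proof}

Let $\chi_i=\exp(2\pi\sqrt{-1}\,u_i)$, a character of the finite group $M/M'$, and put $x_i=(-1)^{2\epsilon_i}\chi_i$. Then $i\in I(y)$ exactly when $x_i(y)\neq1$. A sum of some of the $u_i$ is integral on $M$ exactly when the product of the corresponding characters is trivial. In particular, $\chi_0\cdots\chi_r=1$.

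\begin{proof}[Proof of Theorem~\ref{Cayley}]
Suppose that $P$ has no nontrivial Cayley decomposition. Then no nonempty subfamily of $\chi_1,\ldots,\chi_r$ has trivial product. Expanding $(1-x_1)\cdots(1-x_r)$, we see that its average over $M/M'$ is $1$. So it is nonzero at some $y$, and then $|I(y)|\geq r$. Proposition~\ref{key} gives $n\leq2d$, which proves (1).

Let $m$ be the number of $i$ such that $\chi_i$ is nontrivial. If $m=0$, which is the case when $P$ is spanning, then the $u_i$ give a Cayley decomposition with $q=n-r\leq2d\leq4d-2$. This proves (3), and (2) in this case.

If $m>0$, adding up the $m$ nonintegral functionals gives a decomposition with $q=n-r+m-1$. A nontrivial character takes any given value on at most half of the group, so the average of $|I(y)|$ is at least $m/2$. Hence $n-r+m/2\leq2d$, and $q\leq4d-1-(n-r)$. This proves (2) if $r<n$. If $r=n$, then $I(0)$ is empty, so the maximum of $|I(y)|$ is larger than the average. Then $m<4d$, and again $q\leq4d-2$.
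\end{proof}

\section{Cayley decompositions and binary codes}\label{codes}

In this section we prove Theorem~\ref{sharp}. The examples use the correspondence between lattice simplices and linear codes, as in \cite{BH,Higashitani}, with random codes in place of simplex codes. The upper bound is modeled on Tiet\"av\"ainen's bound for the covering radius of a code in terms of its dual distance \cite{Tietavainen}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{sharp}]
For large $d$, put
\[
j=\lceil d^{1/3}(\log d)^{2/3}\rceil,\qquad m=4d-\lceil8\sqrt{jd}\,\rceil,\qquad t=\lfloor(j-3)/\log_2m\rfloor.
\]
Choose $v_1,\ldots,v_m\in\F_2^j$ uniformly at random among tuples with sum zero, so that any $m-1$ of them are independent and uniform. The probability that some nonempty subfamily of size at most $t$ has sum zero is at most $m^t2^{-j}\leq1/8$. Consider the code $\Gamma\subset\{0,1\}^m$ of all words $(f(v_1),\ldots,f(v_m))$, for linear forms $f$ on $\F_2^j$. All its words have even weight. By Hoeffding's inequality, the probability that some word has weight greater than $m/2+\sqrt{jm}+1$ is at most $2^je^{-2j}<1/2$. Fix a tuple for which neither event occurs.

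Let $S$ be the convex hull of the standard basis of $\R^m$, with respect to the lattice $\Z^m+\frac12\Gamma$, on which the sum of the coordinates is integral. By \cite[Corollary~3.11]{BR}, the degree of $S$ is the largest coordinate sum of a lattice point in $[0,1)^m$. This is at most $m/4+\sqrt{jm}\leq d$. A Cayley decomposition of $S$ partitions $\{1,\ldots,m\}$ into sets $J$ such that the sum of the coordinates in $J$ is integral on the lattice. This means that $\sum_{i\in J}v_i=0$, so $|J|>t$. There are thus at most $m/(t+1)$ summands, and
\[
q(d)\ \geq\ m-\frac{m\log_2m}{j-3}\ =\ 4d-O\big(d^{2/3}(\log d)^{1/3}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{sharp}]
Let $P$ have degree at most $d$, and keep the notation of Section~\ref{existence}. Let $J$ be the set of the $m$ indices with $\chi_i\neq1$. Call a nonempty subset of $J$ a relation if the product of its characters is trivial, and let $l$ be the largest number of pairwise disjoint relations. Such $l$ relations must cover $J$, so $P$ has a decomposition with $q=n-r+m-l$. Let $w\geq m/2$ be the maximum of $|I(y)\cap J|$. By Proposition~\ref{key},
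\begin{equation}\label{gap}
4d-q\ \geq\ (2w-m)+l.
\end{equation}
If $m<d$, then $q\leq3d$. So assume $m\geq d$, and put $b=\lceil m^{2/3}\rceil$. By \eqref{gap}, we may also assume $l<b/32$.

Remove from $J$ a maximal family of disjoint relations of size at most $4m/b$. This removes at most $m/8$ indices. From the remaining indices whose characters have order two, form as many disjoint blocks $B$ of size $b$ as possible. Consider the nonnegative function on $M/M'$ given by
\[
f=\prod_B\frac12\Big(1-\frac1{\sqrt b}\sum_{i\in B}x_i\Big)^2
=\prod_B\Big(1-\frac1{\sqrt b}\sum_{i\in B}x_i+\frac1b\sum_{\{i,i'\}\subset B}x_ix_{i'}\Big),
\]
where the last sum is over two-element subsets. The monomials in its expansion have degree at most $2m/b$. No relation of size at most $4m/b$ is left, so up to sign they are distinct characters, of order at most two. Hence $f$ has average $1$ and is a probability density. With respect to $f$, each $x_i$ in a block has expectation $-1/\sqrt b$. Every character of order two has expectation at most $1/\sqrt b$ in absolute value, and characters of larger order have expectation zero.

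It follows that $x_i=1$ with probability at most $\frac12(1-1/\sqrt b)$ if $i$ is in a block. For $b\geq9$ the same holds if $\chi_i$ has order at least three, since $\chi_i$ then takes each value with probability at most $\max\{\frac13,\frac14(1+1/\sqrt b)\}$. There are at most $m/8+b\leq m/4$ other indices in $J$, and for these the probability is at most $\frac12(1+1/\sqrt b)$. Taking the expectation of $|I(y)\cap J|$ gives
\[
2w-m\ \geq\ \frac m{2\sqrt b}\ \geq\ \frac{d^{2/3}}3,
\]
and the bound follows from \eqref{gap}.
\end{proof}

\section{Nearly optimal bounds for the normalized volume}\label{bounds}

We now prove Theorem~\ref{main}. We will find lattice points that lie deep inside projections of the cone over $P$, and use them to estimate the successive minima of the Minkowski sum of the Cayley summands, one at a time.

The Sylvester sequence enters through the following lemma. For $b=1$ it is essentially known. The use of Diophantine approximation goes back to \cite{Hensley,LZ,Pikhurko}, the inequalities between sums and products are Averkov's \cite{Averkov}, and the final comparison is Soundararajan's argument \cite{Sound}; see also \cite{AKN15,AI}. What we need is that the threshold depends only on $p-b$.

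\begin{lemma}\label{Sylvester}
Let $b$ and $e$ be positive integers, and let $0<\eta<1/(s_{e+1}-1)$. Suppose that $\lambda_1,\ldots,\lambda_p$ are nonnegative real numbers with sum at least $b-\eta$, and that $p\leq b+e-1$. Then there is an integer $m$ with $1\leq m<b/\eta$ and
\[
\sum_{i=1}^p\lfloor(m+1)\lambda_i\rfloor\ \geq\ mb.
\]
\end{lemma}

\begin{proof}
We use induction on $p$. After decreasing the $\lambda_i$ and discarding zeros, we may assume that their sum is $b-\eta$ and that $\lambda_1\geq\cdots\geq\lambda_p>0$. If $p=1$, then $m=1$ works, since $\eta<1/2$. If $p\geq2$ and $\lambda_1\geq1$, then $b\geq2$. In this case we replace $\lambda_1,\lambda_2$ by the single number $\lambda_1+\lambda_2-1$, and $b$ by $b-1$. The induction hypothesis gives the result, because
\[
\lfloor(m+1)\lambda_1\rfloor+\lfloor(m+1)\lambda_2\rfloor\ \geq\ \lfloor(m+1)(\lambda_1+\lambda_2-1)\rfloor+m.
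\]
So assume that every $\lambda_i$ is less than one. Then $p\geq b$. Put $R_j=b-\lambda_1-\cdots-\lambda_j\geq\eta$.

We claim that $R_j<\lambda_1\cdots\lambda_j$ for some $j$. Let $y_1,y_2,\ldots$ be the sequence of $b-1$ ones followed by $1/s_1,1/s_2,\ldots$. For $j\geq b$ we have
\[
b-y_1-\cdots-y_j\ =\ y_1\cdots y_j\ =\ 1/(s_{j-b+2}-1).
\]
Put $D_j=\sum_{i\leq j}(y_i-\lambda_i)$. Then $D_p=\eta-1/(s_{p-b+2}-1)$ is negative. Let $j$ be the first index with $D_j<0$. Then $j\geq b$, and summation by parts gives
\[
\log\frac{y_1\cdots y_j}{\lambda_1\cdots\lambda_j}\ \leq\ \sum_{i\leq j}\frac{y_i-\lambda_i}{\lambda_i}\ =\ \frac{D_j}{\lambda_j}+\sum_{i<j}D_i\Big(\frac1{\lambda_i}-\frac1{\lambda_{i+1}}\Big)\ <\ 0.
\]
Hence $R_j=D_j+y_1\cdots y_j<\lambda_1\cdots\lambda_j$, as claimed.

The points $(m,m_1,\ldots,m_j)\in\R^{j+1}$ with
\[
|m\lambda_i-m_i|<\lambda_i\quad(1\leq i\leq j),\qquad|mb-m_1-\cdots-m_j|<1
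\]
form a symmetric parallelepiped of volume $2^{j+1}\lambda_1\cdots\lambda_j/R_j>2^{j+1}$. By Minkowski's theorem, it contains a nonzero integer point. Since $\lambda_i<1$, this point has $m\neq0$, and we may take $m>0$. Then $\sum m_i=mb$ and $m_i\leq\lfloor(m+1)\lambda_i\rfloor$. Finally, $m\eta\leq mR_j=\sum_{i\leq j}(m_i-m\lambda_i)<b$.
\end{proof}

For the rest of this section, let $P=P_0*\cdots*P_l$ have degree $d\geq1$ and dimension $n=q+l$, with the $P_i$ in $\R^q$. Then $q\geq1$. Let $\sigma\subset\R^q\times\R^{l+1}$ be the cone over $P$. The height is now the sum of the last $l+1$ coordinates, and $\sigma$ has exactly $k=h^*_d$ interior lattice points of height
\[
c=q+l+1-d.
\]
The fiber of $\sigma$ over $(1,\ldots,1)$ is the $q$-dimensional polytope $K=P_0+\cdots+P_l$. Let $z_K$ be the centroid of $K$, so that $z=(z_K,1,\ldots,1)$ is in the interior of $\sigma$. We identify $\R^q$ with $\R^q\times0$. For $1\leq j\leq q$, put
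\[
\tau_j=\frac1{4q\,(s_{e+1}-1)},\qquad\text{where }e=\max\{1,d-j\}.
\]

\begin{proposition}\label{deep}
For every rational subspace $E\subset\R^q$ of dimension $j\geq1$, there is a point $y\in\tau_jz+\sigma$ of height $c$ such that $y+E$ contains a lattice point.
\end{proposition}

\begin{proof}
Project along $E$, and write $\bar\sigma$ and $\bar z$ for the images of $\sigma$ and $z$. Then $\bar\sigma$ is the cone over the Cayley sum of the images of the $P_i$. It has dimension $q-j+l+1$, and it has an interior lattice point of height $c$. Choose a lattice point $x$ of height $c$ and a number $\tau>0$ such that $x-\tau\bar z\in\bar\sigma$, with $\tau$ as large as possible. It suffices to show that $\tau\geq\tau_j$. Suppose that $\tau<\tau_j$.

The point $x-\tau\bar z$ is on the boundary of $\bar\sigma$. By Carath\'eodory's theorem,
\[
x=\tau\bar z+\lambda_1a_1+\cdots+\lambda_Na_N,\qquad N\leq q-j+l,
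\]
where the $\lambda_i$ are positive and the $a_i$ are vertices of the projected Cayley sum. The last $l+1$ coordinates of $x$ are integers and $0<\tau<1$, so each of the $l+1$ summands contains some $a_i$. Number the vertices so that $a_{p+1},\ldots,a_N$ are those that are alone in their summand. For $i>p$, the number $\mu_i=\lambda_i+\tau$ is a coordinate of $x$, hence a positive integer. The vertices $a_1,\ldots,a_p$ occupy $t\leq p/2$ summands. Since $N-p+t=l+1$, we have $t\leq p-t=N-l-1<q$.

If $p=0$, then $2x-\sum\mu_ia_i=2\tau\bar z+\sum(\mu_i-2\tau)a_i$ is a lattice point of height $c$ in $2\tau\bar z+\bar\sigma$, contrary to the choice of $\tau$. So $p>0$. After replacing $x$ by $x+\sum_{i>p}(\mu_i-1)(a_1-a_i)$, we may assume that $\lambda_i=1-\tau$ for $i>p$. Then
\[
b=c-(N-p)=\lambda_1+\cdots+\lambda_p+t\tau
\]
is a positive integer. It satisfies
\[
b=q-d+t\leq2q\qquad\text{and}\qquad p-b=N-c\leq d-j-1\leq e-1.
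\]

Lemma~\ref{Sylvester} therefore applies to $\lambda_1,\ldots,\lambda_p$ with $\eta=4q\tau$. It gives an integer $m$ with $1\leq m<1/(2\tau)$, and integers $m_i\leq(m+1)\lambda_i$, for $i\leq p$, with sum $mb$. For $i>p$, put $m_i=m$. Since $(m+1)\tau<1$, we have $m_i\leq(m+1)\lambda_i$ for these $i$ as well. Now
\[
(m+1)x-\sum_{i=1}^Nm_ia_i
\]
is a lattice point in $(m+1)\tau\bar z+\bar\sigma$, of height $(m+1)c-mb-m(N-p)=c$. This again contradicts the choice of $\tau$.
\end{proof}

\begin{theorem}\label{volume bound}
With the notation above,
\[
\Vol(P)\ \leq\ q!\,\big(8q(q+1)^2\big)^q\cdot k\cdot(s_d-1)^2.
\]
\end{theorem}

\begin{proof}
We first compare $P$ with $K$, by integrating over the fibers of the Cayley projection as in \cite{HNP}. Mixed volumes are nonnegative, so
\[
\vol(\lambda_0P_0+\cdots+\lambda_lP_l)=\sum_{|\alpha|=q}c_\alpha\lambda^\alpha,\qquad c_\alpha\geq0.
\]
The integral of $\lambda^\alpha$ over the unimodular $l$-simplex is $\alpha_0!\cdots\alpha_l!/n!$. Hence
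\begin{equation}\label{PK}
\Vol(P)=\sum_\alpha\alpha_0!\cdots\alpha_l!\,c_\alpha\ \leq\ q!\vol(K).
\end{equation}

Give $\R^q$ the norm with unit ball $K-K$. Let $\nu_1\leq\cdots\leq\nu_q$ be its successive minima, attained by independent lattice vectors $v_1,\ldots,v_q$. The Brunn--Minkowski inequality and Minkowski's second theorem \cite{GL} give
\begin{equation}\label{minima}
\vol(K)\ \leq\ 2^{-q}\vol(K-K)\ \leq\ \frac1{\nu_1\cdots\nu_q}.
\end{equation}
Put $\beta_j=\tau_j/(q+1)^2$, so that $\beta_1\leq\cdots\leq\beta_q$. We claim that
\begin{equation}\label{count}
\prod_{i=1}^q\frac{\beta_i}{\nu_i}\ \leq\ k.
\end{equation}
This is clear if $\nu_j>\beta_j$ for all $j$. Otherwise, let $j$ be the largest index with $\nu_j\leq\beta_j$, and let $y$ be the point given by Proposition~\ref{deep} for the span $E$ of $v_1,\ldots,v_j$. The centroid satisfies Minkowski's inclusion $z_K-K\subset q(K-z_K)$, so $K-K\subset(q+1)(K-z_K)$. It follows that $y+v$ is in the interior of $\sigma$ whenever $v\in\R^q$ has norm less than $\tau_j/(q+1)$. In particular, the interior of $\sigma$ contains all points
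\[
y+t_1v_1+\cdots+t_jv_j,\qquad|t_i|\leq\beta_j/\nu_i.
\]
These points have height $c$, and they are lattice points when $(t_1,\ldots,t_j)$ lies in a suitable translate of $\Z^j$. Since $\beta_j/\nu_i\geq1$ for $i\leq j$, we get
\[
k\ \geq\ \prod_{i\leq j}\lfloor2\beta_j/\nu_i\rfloor\ \geq\ \prod_{i\leq j}\frac{\beta_i}{\nu_i}.
\]
The factors with $i>j$ in \eqref{count} are less than one, so the claim follows.

Finally, $(s_3-1)\cdots(s_d-1)\leq s_1\cdots s_{d-1}(s_d-1)=(s_d-1)^2$, where the first product is empty for $d\leq2$. Since $s_2-1=2$, this gives
\[
\frac1{\beta_1\cdots\beta_q}\ \leq\ \big(4q(q+1)^2\big)^q\cdot2^q\cdot(s_d-1)^2.
\]
Combining this with \eqref{PK}, \eqref{minima}, and \eqref{count} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{Cayley}(2), we may apply Theorem~\ref{volume bound} with $q+1\leq4d$. Then $q!\,(8q(q+1)^2)^q\leq(8(4d)^4)^{4d}\leq(8d)^{16d}$.
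\end{proof}

\section{Appendix: Adjoint bundles and dual defects of toric varieties}

Let $X$ be a normal projective toric variety of dimension $n$, and let $L$ be an ample line bundle on $X$ with polytope $P$. The sections of $K_X+tL$ correspond to the interior lattice points of $tP$, so our results can be read as statements in adjunction theory, as in the appendix of \cite{HNP}. The proof of Proposition~\ref{key} also bounds the dual defect of the image $X_A$ of $X$ under the complete linear system of $L$. The dual defect is the codimension of the dual variety minus one, and it is $n$ for $\PP^n$ in its identity embedding. For smooth $X$, the second part of the following theorem is due to Dickenstein and Nill \cite{DN}.

\begin{theorem}\label{toric}
Suppose that $H^0(X,K_X+(n-d)L)=0$, where $1\leq d<n$.
\begin{enumerate}
\item There are a toric variety $Y$, line bundles $L_0,\ldots,L_l$ on $Y$, and a proper birational toric morphism $\PP_Y(L_0\oplus\cdots\oplus L_l)\to X$ that pulls $L$ back to $\cO(1)$, with $\dim Y\leq4d-2$. If $n>2d$, then one can also arrange that $l\geq1$.
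\item The dual defect of $X_A$ is at least $n-2d$.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis says that $P$ has degree at most $d$. By the proof of \cite[Theorem~5.1]{HNP}, a decomposition of $P$ into $l+1$ Cayley summands in $\R^q$ gives a morphism as in (1) with $\dim Y=q$. Take $q$ as small as possible and apply Theorem~\ref{Cayley}. If $P$ has degree zero, then it is a unimodular simplex and $q=0$.

The variety $\Delta$ in the proof of Lemma~\ref{contact} is the affine cone over the dual variety of $X_A$, and its codimension is $\dim V=n+1-\rho$. The dual defect is therefore $n-\rho$, and $\rho\leq2d$ by \eqref{rank}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem{Averkov} G.~Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. \textbf{26} (2012).

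\bibitem{AKN15} G.~Averkov, J.~Kr\"umpelmann, and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015).

\bibitem{AKN20} G.~Averkov, J.~Kr\"umpelmann, and B.~Nill, \emph{Lattice simplices with a fixed positive number of interior lattice points: a nearly optimal volume bound}, Int. Math. Res. Not. (2020).

\bibitem{BH} V.~Batyrev and J.~Hofscheier, \emph{Lattice polytopes, finite abelian subgroups in $\mathrm{SL}(n,\C)$ and coding theory}, arXiv:1309.5312.

\bibitem{BR} M.~Beck and S.~Robins, \emph{Computing the continuous discretely}, Springer, 2007.

\bibitem{Brylinski} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986).

\bibitem{CLS} D.~Cox, J.~Little, and H.~Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.

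\bibitem{DK} V.~Danilov and A.~Khovanski\u{\i}, \emph{Newton polyhedra and an algorithm for computing Hodge--Deligne numbers}, Math. USSR-Izv. \textbf{29} (1987).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem{DN} A.~Dickenstein and B.~Nill, \emph{A simple combinatorial criterion for projective toric manifolds with dual defect}, Math. Res. Lett. \textbf{17} (2010).

\bibitem{DHNP} S.~Di~Rocco, C.~Haase, B.~Nill, and A.~Paffenholz, \emph{Polyhedral adjunction theory}, Algebra Number Theory \textbf{7} (2013).

\bibitem{FI} K.~Furukawa and A.~Ito, \emph{A combinatorial description of dual defects of toric varieties}, Commun. Contemp. Math. \textbf{23} (2021).

\bibitem{GH} S.~Garz\'on Mora and C.~Haase, \emph{Fine polyhedral adjunction theory}, arXiv:2302.04074.

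\bibitem{GKZ} I.~Gelfand, M.~Kapranov, and A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{GL} P.~Gruber and C.~Lekkerkerker, \emph{Geometry of numbers}, second ed., North-Holland, 1987.

\bibitem{HNP} C.~Haase, B.~Nill, and S.~Payne, \emph{Cayley decompositions of lattice polytopes and upper bounds for $h^*$-polynomials}, J. Reine Angew. Math. \textbf{637} (2009).

\bibitem{Hensley} D.~Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. \textbf{105} (1983).

\bibitem{Higashitani} A.~Higashitani, \emph{Lattice simplices of maximal dimension with a given degree}, arXiv:1605.00273.

\bibitem{Ito} A.~Ito, \emph{Algebro-geometric characterization of Cayley polytopes}, Adv. Math. \textbf{270} (2015).

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{LZ} J.~Lagarias and G.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991).

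\bibitem{LTTZ} F.~Liu, J.~Tang, S.~Tao, and Z.~Zhang, \emph{The Zaks--Perles--Wills volume conjecture I: three-dimensional lattice polytopes}, arXiv:2611.22337.

\bibitem{Nill} B.~Nill, \emph{Lattice polytopes having $h^*$-polynomials with given degree and linear coefficient}, European J. Combin. \textbf{29} (2008).

\bibitem{NP} B.~Nill and A.~Padrol, \emph{The degree of point configurations: Ehrhart theory, Tverberg points and almost neighborly polytopes}, arXiv:1209.5712.

\bibitem{Pikhurko} O.~Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika \textbf{48} (2001).

\bibitem{Sound} K.~Soundararajan, \emph{Approximating $1$ from below using $n$ Egyptian fractions}, arXiv:math/0502247.

\bibitem{Tietavainen} A.~Tiet\"av\"ainen, \emph{An upper bound on the covering radius as a function of the dual distance}, IEEE Trans. Inform. Theory \textbf{36} (1990).

\bibitem{Treutlein} J.~Treutlein, \emph{Lattice polytopes of degree $2$}, arXiv:0706.4178.

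\bibitem{Tsuchiya} A.~Tsuchiya, \emph{Scott-type inequalities for trinomial $h^*$-polynomials}, arXiv:2610.35287.

\bibitem{ZPW} J.~Zaks, M.~Perles, and J.~Wills, \emph{On lattice polytopes having interior lattice points}, Elem. Math. \textbf{37} (1982).

\end{thebibliography}

\end{document}
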